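\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\renewcommand{\theprop}{\Alph{prop}}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\pr}{\mathsf{p}}
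\newcommand{\pl}{\partial}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Ricci flow singularities with arbitrary blowup exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Angenent, Isenberg, and Knopf constructed compact Ricci flows whose curvature blows up at the rates $(T-t)^{-2+2/k}$, $k\geq3$, and asked what other rates compact solutions can have. We determine all power rates in dimensions four and higher. For every real number $p>1$, we construct a solution on $2\CP\#6\CPb$ whose maximal curvature is asymptotic to $(T-t)^{-p}$. Thus in each dimension $n\geq4$, the blowup exponents of compact solutions fill the whole interval $[1,\infty)$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A Ricci flow on a closed manifold that becomes singular at a time $T<\infty$ satisfies $\max|\Rm|\geq c/(T-t)$; see \cite{Ham95}. We say that such a solution has \emph{blowup exponent} $p$ if
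\begin{equation}\label{rate}
  \max_{M}|\Rm(\cdot,t)|\sim\frac{C}{(T-t)^{p}}\qquad(t\nearrow T)
\end{equation}
for some $C>0$. Necessarily $p\geq1$. The shrinking sphere has $p=1$, and solutions with $p>1$ are Type-II. The first compact Type-II solutions are due to Gu and Zhu \cite{GZ08}, whose argument gives no rate. Angenent, Isenberg, and Knopf \cite{AIK15} then produced degenerate neckpinches with the exponents $2-2/k$, for all integers $k\geq3$. They observed that these values are discrete and asked whether compact solutions can blow up at other rates.

Further values have been found since. Stolarski \cite{Sto19} built high-dimensional doubly warped products whose curvature grows at least like an arbitrarily large power of $(T-t)^{-1}$. The preprint \cite{OAI26} proves two-sided bounds for some of these, with an unbounded discrete set of exponents. In these examples, as in \cite{AIK15}, the exponent is read off from the spectrum of a fixed cylinder or cone, so only countably many values arise. To our knowledge, a continuum of exponents has been obtained only on noncompact manifolds. There Wu \cite{Wu14} realized every $p\geq2$ by prescribing the initial metric at spatial infinity, a freedom that a closed manifold does not offer.

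We show here that from dimension four on, compact solutions nevertheless attain every exponent that the lower bound allows.

\begin{main}
Let $M=2\CP\#6\CPb$. For all real numbers $p>1$ and $C>0$, there is a smooth Ricci flow $(M,g(t))$, $0\leq t<T<\infty$, such that
\[
  \lim_{t\nearrow T}\,(T-t)^p\max_M|\Rm(\cdot,t)|=C.
\]

The metrics $(T-t)^{-1}g(t)$ converge to a compact K\"ahler--Einstein orbifold with one singular point. The convergence is in the Gromov--Hausdorff sense, and is smooth up to diffeomorphisms away from that point.

The metrics $(T-t)^{-p}g(t)$, based at points of maximal curvature, converge smoothly to an Eguchi--Hanson metric.

In every dimension $n\geq4$, the set of blowup exponents of Ricci flows on closed $n$-manifolds is therefore exactly $[1,\infty)$.
\end{main}

In particular, there is no gap above the Type-I rate, and exponents can be irrational. The theorem says nothing about dimension three. Our solutions are found by tuning finitely many parameters, and we do not claim that they are stable.

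\medskip

The continuous parameter comes from a moduli space. Suppose that the singular point of a shrinking Einstein orbifold is resolved by a small Eguchi--Hanson space. The area of the two-sphere in that space then decays like a power of $T-t$, and the power depends on the Weyl curvature of the orbifold at the singular point. We take the orbifold to be a nodal del Pezzo surface of degree two, and we insert the Eguchi--Hanson space with the orientation opposite to the complex one. As the surface moves through its moduli space, the power takes every value in $(1,\infty)$.

Several ingredients have a history. Brendle and Kapouleas \cite{BK17} glued oppositely oriented Eguchi--Hanson spaces to obtain an ancient Ricci flow, and our Lemma~\ref{Liouville} is a version of their Liouville theorem. The interaction between an Eguchi--Hanson space and the curvature of an orbifold was computed by Biquard \cite{Biq13}. The work closest to ours is that of Deruelle and Ozuch \cite{DO24}. They found the evolution law \eqref{law} below, and used it to construct ancient and immortal solutions with orbifold limits. We derive that law again, since its constants matter here. Appleton \cite{App23} showed that the Eguchi--Hanson metric occurs as a finite-time singularity model on noncompact manifolds. The K\"ahler--Einstein metrics we use are provided by Odaka, Spotti, and Sun \cite{OSS16}. Our choice of initial data by a topological argument follows the strategy of \cite{AIK15}, with Brouwer's theorem in place of Wa\.zewski's.

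\medskip

Section~\ref{Coordinates} sets up coordinates in the two regions of the solution, and Section~\ref{Formal} constructs the formal solution. Section~\ref{Outline} reduces the main theorem to a geometric statement and an analytic one. The first is proved in Section~\ref{Orbifolds}, and the second in Sections~\ref{Tube}--\ref{InitialData}.

\section{Coordinates for the two regions}\label{Coordinates}

We identify symmetric two-tensors and two-forms with endomorphisms. The curvature operator $\cR$ is normalized to be the identity on the unit sphere. The Lichnerowicz Laplacian $\Delta_L$ has the sign of $\Delta=\tr\nabla^2$. We fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

We orient $\R^4=\HH$ by $(1,i,j,k)$ and denote its metric by $\delta$. Left multiplication by imaginary quaternions gives the self-dual forms, so $\Lambda^+=\operatorname{Im}\HH=\R^3$. Right multiplication gives the anti-self-dual forms.

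\subsection{Coordinates for the tip region}
For $y\in\HH$ with $s:=|y|>1$, put $F:=1-s^{-4}$. The Eguchi--Hanson metric $g_X$ \cite{EH79} is the metric on $\{s>1\}/\{\pm1\}$ with orthonormal frame
\[
  e_0=F^{1/2}\,\frac ys,\qquad e_1=F^{-1/2}\,\frac{iy}s,\qquad
  e_2=\frac{jy}s,\qquad e_3=\frac{ky}s.
\]
Its completion $X\cong T^*S^2$ is obtained by adding a sphere of self-intersection $-2$ at $s=1$. The function $s$ is smooth on $X$, the volume form is the Euclidean one, and $|\Rm|\leq Cs^{-6}$. Let $I,J,K$ act on the frame as left multiplication by $i,j,k$ acts on $(1,i,j,k)$. These complex structures are parallel. One computes that
\[
  \nabla(s^2/2)=Fy,\qquad \nabla^2(s^2/2)=1+\phi,\qquad\text{where}\quad
  \phi:=s^{-4}\operatorname{diag}(1,1,-1,-1).
\]
For $\xi=\xi_0+\xi_1i+\xi_2j+\xi_3k$, the vector field
\[
  Y_\xi:=(\xi_0+\xi_1I+\xi_2J+\xi_3K)\nabla(s^2/2)
  =\xi_0Fy+\xi_1iy+F^{1/2}(\xi_2j+\xi_3k)y
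\]
is harmonic and has constant divergence. Since $\phi$ commutes with $I$ and anticommutes with $J$ and $K$,
\begin{equation}\label{LieY}
  \tfrac12\cL_{Y_\xi}g_X=\xi_0+(\xi_0+\xi_2J+\xi_3K)\phi.
\end{equation}
Hence $\phi$, $J\phi$, and $K\phi$ are trace-free, divergence-free, and annihilated by $\Delta_L$.

We need all rotations and dilations of $X$ at once. The circle acts on $\HH^\times\times X$ by $(q,y)\mapsto(qe^{-i\theta},e^{i\theta}y)$. The quotient is a bundle over $\R^3\setminus\{0\}$, with projection $\zeta=qi\bar q$. Its fiber $X_\zeta$ carries the metric $g_\zeta:=|q|^2g_X$, whose length scale is
\[
  \ell:=|q|=|\zeta|^{1/2}.
\]
The product $qy$ is invariant under the circle. From now on we call it $y$, and again write $s=|y|$. This coordinate identifies the complement of the two-sphere in $X_\zeta$ with $\{s>\ell\}\subset\HH/\{\pm1\}$.

The vectors $(q\xi,-Y_\xi)$ form a circle-invariant distribution that contains the orbits. So they define a connection on the bundle. Left multiplication on $q$ preserves this connection and acts on the fibers by homotheties. Let $D_a$ be the horizontal lift of $\pl/\pl\zeta^a$, and define tensors on the fibers by
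\[
  \phi_a:=\cL_{D_a}g_\zeta\qquad(a=1,2,3).
\]
At $q=1$, the vector $(\xi,-Y_\xi)$ projects to $2(\xi_0i+\xi_3j-\xi_2k)$ and changes the metric at the rate $2\xi_0g_X-\cL_{Y_\xi}g_X$. By \eqref{LieY},
\begin{equation}\label{phia}
  \phi_1=-\phi,\qquad\phi_2=-K\phi,\qquad\phi_3=J\phi\qquad\text{at }\zeta=i.
\end{equation}
Homogeneity then gives, for every $\zeta$,
\begin{equation}\label{Gram}
  \langle\phi_a,\phi_b\rangle=4\ell^4s^{-8}\delta_{ab},\qquad
  \int_{X_\zeta}\langle\phi_a,\phi_b\rangle=\pi^2\delta_{ab}.
\end{equation}

We write $S=\cO(f)$ if $|\nabla^mS|\leq C_m f s^{-m}$ for every $m\geq0$, uniformly in all parameters. The formulas above show that on $X_\zeta$,
\begin{equation}\label{symbols}
  \phi_a=\cO(\ell^2s^{-4}),\qquad \cL_{D_b}\phi_a=\cO(s^{-4}),\qquad D_as=\cO(\ell^2s^{-3}).
\end{equation}
Where $s\geq2\ell$, they also show that $g_\zeta-\delta=\cO(\ell^4s^{-4})$, and that $D_a=\pl/\pl\zeta^a+A_a$ for vertical fields $A_a=\cO(\ell^2s^{-3})$.

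\subsection{The linearized flow in the tip region}
The next two lemmas are known in substance; compare \cite{Biq13,BK17}. We include short proofs.

\begin{lemma}\label{Stokes}
On a complete oriented four-orbifold with one end, which is asymptotically locally Euclidean (ALE) with radial coordinate $r$, an exact anti-self-dual form $\alpha$ with $|\alpha|\leq Cr^{-3}$ vanishes.
\end{lemma}

\begin{proof}
Radial integration from infinity gives a primitive of $\alpha$ on the end, of size at most $Cr^{-2}$. The end has no real first cohomology, so $\alpha$ has a global primitive with the same decay. Stokes' theorem then gives $\int|\alpha|^2=-\int\alpha\wedge\alpha=0$.
\end{proof}

\begin{lemma}\label{Liouville}
Let $h$ solve $\pl_th=\Delta_Lh$ on $X\times(-\infty,0]$. If $|h|\leq C/s$, and if $\int\langle h,\phi_a\rangle=0$ for all $a$ and $t$, then $h=0$.
\end{lemma}

\begin{proof}
A trace-free symmetric tensor can be written uniquely as $I\alpha_1+J\alpha_2+K\alpha_3$ with anti-self-dual forms $\alpha_a$. The operator $-\Delta_L$ acts on each $\alpha_a$, and on the trace, as the Hodge Laplacian. In particular $\Delta_L\leq0$.

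Suppose first that $h$ is independent of $t$. Its trace vanishes by the maximum principle. For $\alpha=\alpha_a$, the one-form $\rd^*\alpha$ is harmonic and decays, so it vanishes by Bochner's formula. Thus $\alpha$ is closed. The refined Kato inequality $|\nabla\alpha|^2\geq\frac32|\nabla|\alpha||^2$ for such forms \cite{Sea91} yields
\[
  \Delta|\alpha|^{1/2}\geq-C|\Rm||\alpha|^{1/2}\geq-Cs^{-6}\qquad\text{where }\alpha\neq0.
\]
Since $\Delta s^{-3/2}\leq-\frac34s^{-7/2}$, comparison gives $|\alpha|\leq Cs^{-3}$. By Lemma~\ref{Stokes}, $\alpha$ is determined by its class in $H^2(X)=\R$. So the static solutions with $|h|\leq C/s$ form a space of dimension at most three. It is spanned by the $\phi_a$, and hence $h=0$.

In general, interior estimates at scale $s$ give $h_t=\cO(s^{-3})$. So $\int|h_t|^2$ is bounded and nonincreasing in $t$. Take a limit of time translates of $h_t$ toward $t=-\infty$. By dominated convergence, the limit has constant $L^2$ norm, so it lies in the kernel of $\Delta_L$. It is orthogonal to the $\phi_a$, so it vanishes by the static case. Therefore $\int|h_t|^2\equiv0$, and the static case applies to $h$.
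\end{proof}

\subsection{Coordinates for the parabolic region}
We call a compact four-orbifold $(N,g_N)$ \emph{nodal} if $\Rc=\frac12g_N$ and $N$ has exactly one singular point $x_0$, whose group is $\{\pm1\}$. At $x_0$ one has $\cR=\frac16+W$, where $W=W^++W^-$ is the Weyl operator. We define
\[
  \kappa(N):=\text{the lowest eigenvalue of $W$ at $x_0$}.
\]
Choose normal coordinates $y\in\HH/\{\pm1\}$ at $x_0$, oriented so that $\kappa(N)$ is an eigenvalue of $W^+$. With $s=|y|$, we have
\begin{equation}\label{normal}
  g_N=\delta+H+\cO(s^4),\qquad H(u,v):=-\tfrac13\langle\cR(y\wedge u),y\wedge v\rangle.
\end{equation}
Fix $r_0>0$ so small that the coordinates exist and $|g_N-\delta|\leq\frac1{10}$ for $s\leq4r_0$. Extend $s$ from $\{s\leq3r_0\}$ to a smooth function on $N\setminus\{x_0\}$ that exceeds $3r_0$ elsewhere.

With $\tau=-\log(T-t)$, a family $g(\tau)$ solves
\begin{equation}\label{rescaled}
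  \pl_\tau g=-2\Rc(g)+g
\end{equation}
exactly when $(T-t)g$ solves Ricci flow. The metric $g_N$ is a fixed point of \eqref{rescaled}.

\section{The formal solution}\label{Formal}

\subsection{Approximate solutions}
Let $N$ be nodal, and let $\zeta\neq0$ be small. Use the coordinate $y$ to replace $\{s<3r_0\}\subset N$ by $\{s<3r_0\}\subset X_\zeta$. The result is a closed manifold $M_\zeta$, whose diffeomorphism type we denote by $M(N)$. We give it the metric
\[
  G_\zeta:=g_\zeta+\big(1-\chi(s/2\ell)\big)(g_N-\delta)-\big(1-\chi(s/r_0)\big)(g_\zeta-\delta),
\]
which equals $g_\zeta$ for $s\leq2\ell$ and is extended by $g_N$ for $s\geq2r_0$.

The manifolds $M_\zeta$ form a bundle. We extend $D_a$ to it by replacing $A_a$ with $\chi(s/r_0)A_a$, and we put $\tilde\phi_a:=\cL_{D_a}G_\zeta$. The component of a tensor $h$ along $\phi_a$ is measured by
\[
  \pr_a(h):=\frac1{\pi^2}\int_{X_\zeta}\chi\big(s/\sqrt\ell\,\big)\langle h,\phi_a\rangle,
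\]
where the inner product and the measure are those of $g_\zeta$. Estimates of $\pr(h)$ below use that $|\phi_a|=2\ell^2s^{-4}$ and that the radial measure is $\pi^2s^3\,\rd s$ on $s\geq\ell$.

\subsection{Matching}
The parameter $\zeta$ should evolve by
\begin{equation}\label{law}
  \dot\zeta=\sB\zeta,\qquad \sB:=\tfrac13+2W^+(x_0).
\end{equation}
To justify this, we estimate the error that $G_\zeta$ then makes in \eqref{rescaled}, namely
\[
  E_\zeta:=-2\Rc(G_\zeta)+G_\zeta-(\sB\zeta)^a\tilde\phi_a.
\]

\begin{lemma}\label{Error}
One has
\[
  \tilde\phi_a=\cO(\ell^2s^{-4}),\quad |\pr_a(\tilde\phi_b)-\delta_{ab}|\leq C\ell^2,\quad
  E_\zeta=\cO(\ell^4s^{-4}),\quad |\pr(E_\zeta)|\leq C\ell^3.
\]
\end{lemma}

\begin{proof}
For $s\leq r_0$, we have $G_\zeta=g_\zeta+\cO(s^2)$ and $\tilde\phi_a=\phi_a+\cO(\ell^2s^{-2})$. For $s\geq r_0$, we have $\tilde\phi_a=\cO(\ell^2)$. With \eqref{Gram}, this proves the first two claims.

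For $s\leq4\ell$, it follows that $\Rc(G_\zeta)=\cO(1)$. For $4\ell\leq s\leq2r_0$, write $G_\zeta=\delta+a+b$, where $a=g_N-\delta=\cO(s^2)$ and $b=\cO(\ell^4s^{-4})$. Then
\[
  \Rc(\delta+a+b)-\Rc(\delta+a)-\Rc(\delta+b)=\cO(s^{-2}\cdot s^2\cdot\ell^4s^{-4}).
\]
Here $\Rc(\delta+a)=\frac12g_N$, while $\Rc(\delta+b)$ vanishes for $s\leq r_0$ and is $\cO(\ell^4)$ beyond. For $s\geq2r_0$, the error is zero. This proves the third claim.

For the last, put $\tilde H:=(1-\chi(s/2\ell))H$ on all of $X_\zeta$. Linearizing the Ricci tensor at $g_\zeta$, we find for $s\leq2\sqrt\ell$ that $-2\Rc(G_\zeta)+G_\zeta=E'+\cO(s^2)$, where
\[
  E':=\Delta_L\tilde H-\cL_Ug_\zeta+g_\zeta,\qquad U:=\dv\tilde H-\tfrac12\nabla\tr\tilde H,
\]
and all operators are those of $g_\zeta$. The $\cO(s^2)$ term contributes at most $C\ell^3$ to $\pr$. The Euclidean version of $E'$ is $-2\Rc(g_N)(x_0)+\delta=0$, so $E'=\cO(\ell^4s^{-4})$. Removing the cutoff from $\pr(E')$ therefore costs at most $C\ell^4$. It remains to show that
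\begin{equation}\label{obstruction}
  \frac1{\pi^2}\int_{X_\zeta}\langle E',\phi_a\rangle=(\sB\zeta)^a.
\end{equation}

\subsubsection*{Reduction to a boundary term:}
By homogeneity, we may take $\zeta=i$. The tensor $\phi_a$ is trace-free, divergence-free, and annihilated by $\Delta_L$, so the integral is a boundary term at infinity. There $H$ is homogeneous of degree $2$, the leading term $\hat\phi_a$ of $\phi_a$ is homogeneous of degree $-4$, and the leading term of $U$ is $\frac23\Rc(y)=\frac13y$. So the left side of \eqref{obstruction} is the average over $|y|=1$ of
\begin{equation}\label{boundary}
  6\langle H,\hat\phi_a\rangle-\tfrac23\hat\phi_a(y,y).
\end{equation}

\subsubsection*{Computing the average:}
Work in the frame $(y,iy,jy,ky)$, in which $H_{00}=H_{0a}=0$. The self-dual parts of $y\wedge iy$, $y\wedge jy$, $y\wedge ky$ are $1/\sqrt2$ times the standard orthonormal basis of $\Lambda^+$. Their anti-self-dual parts are $1/\sqrt2$ times an orthonormal basis of $\Lambda^-$, which is rotated by Haar measure on $\mathrm{SO}(3)$ as $y$ varies. So \eqref{normal} shows that the average of $H_{ab}$ is $-\frac1{18}\delta_{ab}-\frac16W^+_{ab}$. By \eqref{phia},
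\[
  \langle H,\hat\phi_1\rangle=-H_{11}+H_{22}+H_{33},\qquad
  \langle H,\hat\phi_2\rangle=-2H_{12},\qquad
  \langle H,\hat\phi_3\rangle=-2H_{13},
\]
and $\hat\phi_a(y,y)=-\delta_{a1}$. Since $\tr W^+=0$, the average of \eqref{boundary} is $\frac13\delta_{a1}+2W^+_{a1}$. This proves \eqref{obstruction}.
\end{proof}

\begin{remark}
If $g_N$ is K\"ahler and the coordinates have the complex orientation, then $W^+$ has eigenvalues $\frac13,-\frac16,-\frac16$, and $\sB$ has eigenvalues $1,0,0$. No solution of \eqref{law} decays in that case. This is why the orientation must be reversed.
\end{remark}

\section{Outline of the proof}\label{Outline}

The main theorem follows from two statements.

\begin{prop}\label{PropA}
For every $\kappa<-\frac16$, there is a nodal K\"ahler--Einstein orbifold $N$ with $\kappa(N)=\kappa$ and $M(N)\cong2\CP\#6\CPb$.
\end{prop}

\begin{prop}\label{PropB}
Let $N$ be a nodal orbifold with $\kappa(N)<-\frac16$. Then $M(N)$ carries a Ricci flow with blowup exponent
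\[
  p=\tfrac23-2\kappa(N).
\]
Its rescalings converge to $N$ and to an Eguchi--Hanson metric as in the main theorem.
\end{prop}

Indeed, given $p>1$, take $\kappa=\frac13-\frac p2$. A parabolic rescaling $g\mapsto\mu g$ multiplies the constant in \eqref{rate} by $\mu^{p-1}$, so that constant can be prescribed. Products with flat tori give the exponents $p>1$ in higher dimensions, and round spheres give $p=1$.

The rest of this section sets up the proof of Proposition~\ref{PropB}. The lowest eigenvalue of $\sB$ is $-\nu$, where $\nu:=-\frac13-2\kappa(N)=p-1>0$. Let $\mathbf e$ be a unit eigenvector for it, and put
\[
  \lambda(\tau):=e^{-\nu\tau/2}.
\]
The formal solution is $G_\zeta$ with $\zeta=\lambda^2\mathbf e$.

\subsection{The modulated flow}
Given a path $\zeta(\tau)$, we identify the manifolds $M_{\zeta(\tau)}$ by parallel transport. Then $G:=G_{\zeta(\tau)}$ satisfies $\pl_\tau G=\dot\zeta^a\tilde\phi_a$. We look for $g=G+h$ solving the DeTurck form of \eqref{rescaled},
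\begin{equation}\label{DeTurck}
  \pl_\tau g=-2\Rc(g)+g+\cL_Zg,\qquad Z^m=g^{ab}\big(\Gamma_{ab}^m(g)-\Gamma_{ab}^m(G)\big).
\end{equation}
We are free to choose the path, and we let it respond to $h$. This gives the system
\begin{subequations}\label{system}
\begin{align}
  \pl_\tau h&=\Delta_Lh+h+Q(h)+E_\zeta-\Phi^a\tilde\phi_a,\label{h-eq}\\
  \dot\zeta&=\sB\zeta+\Phi,\qquad\Phi:=\ell^{-2}\pr(h).\label{z-eq}
\end{align}
\end{subequations}
Here the operators are those of $G$, and
\[
  Q(h)=(g^{ab}-G^{ab})\nabla_a\nabla_bh+\nabla h*\nabla h+\Rm(G)*h*h,
\]
where the contractions have coefficients that are smooth in $h$. Any solution of \eqref{system} gives a solution of \eqref{DeTurck}. The purpose of the term $\Phi$ is to damp the component of $h$ along the kernel of $\Delta_L$ at the tip.

Trivialize the bundle $\{M_\zeta\}$ over a convex cone around $\mathbf e$. Then \eqref{system} is a strictly parabolic quasilinear equation on a closed manifold, coupled to an \textsc{ode} through lower-order terms. So smooth initial data have unique smooth solutions for a short time, and these depend continuously on the data.

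\subsection{Defining the tube}
Let $L:=\Delta_L+1$ be the linearized operator of $g_N$. It has discrete spectrum. Fix
\[
  \beta\in\big(\tfrac{12}5,\tfrac52\big)\quad\text{such that $-\gamma:=-\beta\nu/2$ is not an eigenvalue of $L$},
\]
and define
\[
  w:=\frac{\lambda^\beta}s=\frac{e^{-\gamma\tau}}s,\qquad \eta:=\zeta-\lambda^2\mathbf e.
\]
For a solution that starts at time $\tau_0$, let
\[
  \sn(\tau):=\sup_{[\tau_0,\tau]}\max\Big\{\sup\frac{|h|}{w},\ \frac{|\eta|}{\lambda^\beta}\Big\}.
\]
We say that the solution \emph{lies in the tube} as long as $\sn<3$. In the tube, $\ell/\lambda$ tends to $1$ uniformly as $\tau_0\to\infty$, and $w\leq C\lambda^{\beta-1}$ is small.

Let $\cE$ be the span of the eigentensors of $L$ with eigenvalues greater than $-\gamma$, and let $\Pi$ be the orthogonal projection onto $\cE$. Fix $r_1>0$ so small that $\Pi$ maps $\cV:=(1-\chi(s/r_1))\cE$ isomorphically onto $\cE$. Our initial data are $h(\tau_0)=b$ and $\eta(\tau_0)=c$, where $(b,c)$ belongs to the compact convex set
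\[
  \cB:=\big\{(b,c)\in\cV\times\R^3:\ |b|_{g_N}\leq\tfrac12w(\tau_0),\ |c|\leq\tfrac12\lambda(\tau_0)^\beta\big\}.
\]
For large $\tau_0$, these data satisfy $\sn(\tau_0)<1$ and $\pr(b)=0$.

\subsection{Summary of the main estimates}
In Section~\ref{Tube}, we show that in the tube, $\Phi$ is much smaller than $\lambda^\beta$ and $h$ is much smaller than $w$ at the tip. Away from the tip, $h$ solves the linear equation of $g_N$ up to a small source. In Section~\ref{InitialData}, we choose $(b,c)$ to cancel the finitely many modes that would not decay quickly enough. The resulting solution stays in the tube forever.

\section{Constructing the orbifolds}\label{Orbifolds}

\subsection{Del Pezzo surfaces of degree two}
For a quartic curve $\cC\subset\CP$, let $S_\cC$ be the double cover of $\CP$ branched along $\cC$. We consider only quartics whose singularities are nodes or ordinary cusps. These are the stable quartics of geometric invariant theory \cite[Ch.~4]{MFK94}. The surface $S_\cC$ is then an orbifold del Pezzo surface of degree two. It has a point of order two over each node and a point of order three over each cusp, where the \emph{order} of a point is that of its group. We use two known results.

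\smallskip
(i) \emph{Each $S_\cC$ has an orbifold K\"ahler--Einstein metric with $\Rc=\frac12g$, and this metric depends continuously on $\cC$ in the Gromov--Hausdorff topology.} This is contained in the degree-two case of \cite[Theorem~1.1]{OSS16}. The metric is unique up to automorphisms \cite{BBEGZ19}.

\smallskip
(ii) \emph{Take a sequence of these surfaces with base points, and multiply their metrics by constants that are at least $1$. A subsequence converges in the pointed Gromov--Hausdorff sense to a complete Einstein orbifold with finitely many singular points. Volumes of balls converge, and the convergence is smooth away from the singular points of the limit. If the constants tend to infinity, then the limit is Ricci-flat and has one end, on which the metric is $\delta+\cO(r^{-4})$ in ALE coordinates.}

For smooth surfaces, whose volume and Euler characteristic are fixed, this is the compactness theory of \cite{And89,BKN89,Tia90,Ban90}. By (i), each $S_\cC$ is a limit of smooth ones, so the general case follows by a diagonal argument. Smooth convergence at regular points of the limit follows from the $\ve$-regularity theorem of \cite{And90}, since a ball of almost Euclidean volume has no singular point near its center.

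\smallskip
Let $\theta(x,r)$ be the volume of $B(x,r)$ divided by the volume of a Euclidean ball of radius $r$. By the Bishop--Gromov inequality, $\theta(x,r)$ is nonincreasing in $r$. As $r\searrow0$, it tends to the reciprocal of the order of $x$.

\begin{lemma}\label{WeylConv}
Let $(S_i,x_i)\to(S,x)$ be a convergent sequence as in \textup{(ii)}, with each $x_i$ of order two. Then $x$ is singular. If $x$ has order two, the eigenvalues of $W$ at $x_i$ converge to those at $x$.
\end{lemma}

\begin{proof}
The bound $\theta(x_i,r)\leq\frac12$ passes to the limit, so $x$ is singular. Suppose that it has order two, and fix $r$ so that $x$ is the only singular point of $B(x,2r)$. Let $k_i$ be the maximum of $|\Rm|$ on the closure of $B(x_i,r)$, attained at $y_i$.

We claim that $k_i$ is bounded. If not, then along a subsequence $k_i\to\infty$ and $d(x_i,y_i)\to0$. Put $\rho_i:=\max\{k_i^{-1/2},d(x_i,y_i)\}$, and pass to a limit of the metrics $\rho_i^{-2}g_i$ based at $x_i$. For all fixed $a,r'>0$ and all large $i$,
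\[
  \tfrac12\geq\theta(x_i,a\rho_i)\geq\theta(x_i,r'),
\]
and the right side tends to $\theta(x,r')$, which is close to $\frac12$ for small $r'$. So every ball about the base point of the limit has volume ratio $\frac12$. By the equality case of Bishop--Gromov, the limit is $\R^4/\{\pm1\}$.

On the other hand, the derivative estimates for Einstein metrics give $|\Rm|\geq k_i/2$ on $B(y_i,ck_i^{-1/2})$ for a fixed $c\in(0,1)$. This ball contains a point whose distance from $x_i$ lies between $c\rho_i/4$ and $\rho_i$. The rescaled curvature is at least $\frac12$ at these points, which subconverge to a regular point of the flat limit. This contradiction proves the claim.

It follows that $|\nabla\Rm|$ is uniformly bounded on $B(x_i,r/2)$. So the eigenvalues of $W$ at $x_i$ are within $C\ve$ of those at distance $\ve$ from $x_i$, where the convergence is smooth. Let $i\to\infty$ and then $\ve\to0$.
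\end{proof}

\subsection{The bubble at a cusp}
The orbifold in the next lemma is expected to be a Gibbons--Hawking space. We give a direct argument that needs no classification.

\begin{lemma}\label{Bubble}
Let $Y$ be a complete Ricci-flat K\"ahler four-orbifold with finitely many singular points and one end. Suppose that the end is ALE as in \textup{(ii)}, with a group of order three. If $x\in Y$ has order two, then $\Rm(x)\neq0$.
\end{lemma}

\begin{proof}
The orbifold $Y$ is not flat, because $\R^4/\mathbb Z_3$ has no point of order two. By the splitting theorem \cite{BZ94}, its universal orbifold cover has one end. So $\mathbb Z_3$ maps onto the orbifold fundamental group. If that group were $\mathbb Z_3$, the cover would have asymptotic volume ratio $1$ and would be flat. Hence $Y$ is simply connected as an orbifold, and the flat bundle $\Lambda^+$ has a parallel frame $\omega_1,\omega_2,\omega_3$. We may thus choose ALE coordinates $y\in\HH$ in which the group acts by right multiplication by powers of $e^{2\pi i/3}$.

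\subsubsection*{A Killing field:}
The field $V_0=yi$ descends to the end. It is a Euclidean Killing field with anti-self-dual derivative, and $\Delta V_0=\cO(r^{-5})$. Cut it off, and correct it using the Green's operator of the rough Laplacian, whose kernel is bounded by $Cd^{-2}$. This gives a harmonic vector field $V=V_0+\cO(r^{-2})$ on $Y$.

The divergence of $V$ and the components of the self-dual part of $\rd V^\flat$ are harmonic functions that tend to zero. So they vanish. Therefore the forms $\cL_V\omega_a=\rd(\iota_V\omega_a)$ are anti-self-dual. They are the three components of the trace-free symmetric part of $\nabla V$, and they are $\cO(r^{-3})$. By Lemma~\ref{Stokes}, they vanish. Thus $V$ is a Killing field with $\nabla V\in\Lambda^-$.

It follows that $(\nabla V)^2=-\mu^2\operatorname{Id}$ for a function $\mu\geq0$. For $f:=|V|^2$, we get $|\nabla f|^2=4\mu^2f$ and $\Delta f=8\mu^2$. Hence
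\[
  \Delta(1/f)=0\qquad\text{where }V\neq0.
\]
The zeros of $V$ are isolated, since $\mu>0$ there. They include all singular points of $Y$. We multiply $V$ by a constant so that $\mu(x)=1$.

\subsubsection*{Comparison with the distance function:}
Suppose that $\Rm(x)=0$, and let $d$ be the distance from $x$. In normal coordinates at $x$, the field $V$ is linear and the metric is $\delta+O(d^3)$. So
\[
  v:=\frac1f-\frac1{d^2}
\]
tends to $0$ at $x$. It also tends to $0$ at infinity, and to $+\infty$ at the other zeros of $V$. By Laplacian comparison, $v$ is superharmonic away from the zeros. So $v\geq0$.

Since $v$ is bounded near $x$, it is superharmonic across $x$ in a uniformizing chart, and it attains its minimum there. Hence $v\equiv0$. Then $d^{-2}$ is smooth and harmonic on $Y\setminus\{x\}$, and by the divergence theorem, $\theta(x,r)$ is independent of $r$. But this ratio tends to $\frac12$ as $r\to0$ and to $\frac13$ as $r\to\infty$, a contradiction.
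\end{proof}

\subsection{Proof of Proposition~\ref{PropA}}
The quartics that are singular at a fixed point $z\in\CP$ form a projective space. Let $\cU$ be the subset of those that have a node at $z$ and are smooth elsewhere. It is nonempty and Zariski open, hence connected and dense. For $\cC\in\cU$, the surface $S_\cC$ is nodal. By (i) and Lemma~\ref{WeylConv}, $\kappa(S_\cC)$ is a continuous function on $\cU$. To see that it takes every value in $(-\infty,-\frac16)$, we examine two limits.

\subsubsection*{Degeneration to six nodes:}
Let the Klein four-group act diagonally on $S^2\times S^2$ by half-turns about three orthogonal axes. The quotient is a K\"ahler--Einstein del Pezzo surface of degree $8/4=2$ with six points of order two. It is therefore $S_{\cC_0}$ for a quartic $\cC_0$ with six nodes \cite[\S8.7]{Dol12}, one of which we may place at $z$. At every point of this surface, $\cR$ has eigenvalues $\frac12,\frac12,0,0,0,0$, so the lowest eigenvalue of $W$ is $-\frac16$. If $\cC_i\in\cU$ converge to $\cC_0$, then $\kappa(S_{\cC_i})\to-\frac16$ by (i) and Lemma~\ref{WeylConv}.

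\subsubsection*{Degeneration to a cusp:}
Let $\cC_i\in\cU$ converge to a quartic whose only singularity is an ordinary cusp at $z$. By Lemma~\ref{WeylConv}, the singular points $x_i\in S_{\cC_i}$ converge to the point of order three in the limit surface. So there are radii $r_i\to0$ with $\theta(x_i,r_i)=\frac25$.

Let $(Y,x)$ be a limit of the metrics $r_i^{-2}g_i$ based at $x_i$. It is Ricci-flat and K\"ahler, and it satisfies
\[
  \theta(x,1)=\tfrac25,\qquad \tfrac13\leq\theta(x,r)\leq\tfrac12\quad\text{for all }r.
\]
The limits of $\theta(x,r)$ at $0$ and $\infty$ are reciprocals of integers. So $x$ has order two, and the group at infinity has order three. By Lemma~\ref{Bubble}, the trace-free operator $W(x)$ is nonzero, so it has a negative eigenvalue. By Lemma~\ref{WeylConv}, $r_i^2\kappa(S_{\cC_i})$ subconverges to a negative number. Thus $\kappa(S_\cC)$ is unbounded below on $\cU$.

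\subsubsection*{The underlying manifold:}
If $\kappa(S_\cC)<-\frac16$, then it is an eigenvalue of $W^-$ for the complex orientation. So $M(S_\cC)$ arises from the minimal resolution of $S_\cC$ by removing a tubular neighborhood of the exceptional $(-2)$-curve $\Sigma$ and gluing it back with the opposite orientation. Since $\cU$ is connected, the diffeomorphism type of the result does not depend on $\cC\in\cU$.

We may therefore take the resolution to be $\CP$ blown up at six general points, and then at a general point of the last exceptional curve. That curve becomes $\Sigma$, and it meets the new exceptional curve $\Sigma_1$ once. The plumbing of $\Sigma$ and $\Sigma_1$ is the preimage of a ball in $\CP\#5\CPb$.

Reglue by $(z_1,z_2)\mapsto(z_1,\bar z_2)$, where $\Sigma_1$ corresponds to $\{z_2=0\}$. The plumbing is replaced by that of two spheres $\Sigma'$ and $\Sigma_1'$, with $\Sigma'\cdot\Sigma'=2$ and $\Sigma'\cdot\Sigma_1'=1$. The rational classes $\Sigma_1+\frac12\Sigma$ and $\Sigma_1'-\frac12\Sigma'$ come from the same class in the common complement. So both have square $-\frac12$, which gives $\Sigma_1'\cdot\Sigma_1'=0$. The new plumbing is thus a punctured $S^2\times S^2$, and
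\[
  M(S_\cC)\cong\CP\#5\CPb\#(S^2\times S^2)\cong2\CP\#6\CPb.
\]
This completes the proof of Proposition~\ref{PropA}.\qed

\section{Analysis of solutions in the tube}\label{Tube}

In this section, $(h,\zeta)$ is a solution of \eqref{system} with data in $\cB$, considered as long as it lies in the tube. We take $\tau_0$ large. Constants may depend on $N$, $\beta$, and $\cV$, but not on $\tau_0$ or on the data.

\subsection{Estimates in the tip region}

\begin{lemma}\label{Derivatives}
One has $|\Phi|+|\dot\zeta|\leq C\lambda^{\beta-1}$ and $h=\cO(w)$. The solution exists until $\sn$ reaches $3$.
\end{lemma}

\begin{proof}
The first bound follows from $|\Phi|\leq C\int_\ell^\infty ws^{-4}s^3\,\rd s\leq C\lambda^{\beta-1}$. With \eqref{symbols} and Lemma~\ref{Error}, it gives
\begin{equation}\label{slow}
  \pl_\tau G=\cO(\lambda^{\beta-1}s^{-2}),\qquad |\pl_\tau s|\leq C\lambda^{\beta-1}s^{-1},\qquad
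  E_\zeta-\Phi^a\tilde\phi_a=\cO(ws^{-2}).
\end{equation}
Also $\Rm(G)=\cO(s^{-2})$ and $|\nabla s|\leq C$.

Consider a backward parabolic cylinder whose radius is a small fixed multiple of the value of $s$ at its center. On it, $s$, $\lambda$, and $G$ change by bounded factors. After we rescale it to unit size, the curvature of $G$, the tensor $\pl_\tau G$, and the source are bounded with all spatial derivatives, and $|h|$ is small. Shi's Bernstein estimates for the Ricci--DeTurck equation \cite{Shi89} then bound all spatial derivatives of $h$ on a smaller cylinder.

We may now view \eqref{h-eq} as a linear equation for $h$ with principal part $g^{ab}\nabla_a\nabla_b$, whose coefficients are bounded with all spatial derivatives. The linear interior estimates give $h=\cO(w)$. Both steps hold up to the time $\tau_0$, because $b=\cO(w)$. These bounds allow us to continue the solution past any finite time before $\sn$ reaches $3$.
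\end{proof}

The damping in \eqref{system} improves the bound on $\Phi$.

\begin{lemma}\label{Damping}
One has $|\Phi|\leq C\lambda^{14/5}$. Consequently $|\dot\zeta|\leq C\lambda^2$ and
\begin{equation}\label{small}
  Q(h)+E_\zeta-\Phi^a\tilde\phi_a=\cO(\lambda^{1/2}ws^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
We differentiate $\pr(h)$ in time and estimate each term.

By \eqref{symbols}, the terms in which the derivative falls on the cutoff, on $\phi_a$, or on $g_\zeta$ are bounded by
\[
  C|\dot\zeta|\int_\ell^\infty ws^{-4}s^3\,\rd s\leq C\lambda^{2\beta-2}.
\]
Since $Q(h)=\cO(w^2s^{-2})$, we also have $|\pr(Q(h))|\leq C\lambda^{2\beta-2}$. Lemma~\ref{Error} gives $|\pr(E_\zeta)|\leq C\lambda^3$.

Since $G=g_\zeta+\cO(s^2)$, the tensor $\Delta_Lh+h$ differs from $\Delta_L^{g_\zeta}h$ by $\cO(w)$. The difference contributes at most $C\lambda^{\beta+1}$. In $\pr(\Delta_L^{g_\zeta}h)$, we integrate by parts. Because $\Delta_L^{g_\zeta}\phi_a=0$, only the annulus where $s$ is comparable to $\rho:=\sqrt\ell$ contributes, and it contributes at most
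\[
  C\,\frac{\lambda^\beta}{\rho}\cdot\frac{\ell^2}{\rho^{6}}\cdot\rho^4\leq C\lambda^{\beta+1/2}.
\]

All these exponents exceed $\frac{14}5$. The remaining term is $-\ell^{-2}\pr_b(h)\,\pr(\tilde\phi_b)$. So Lemma~\ref{Error} shows that, wherever $\pr(h)\neq0$,
\[
  \frac{\rd}{\rd\tau}|\pr(h)|\leq-\tfrac12\lambda^{-2}|\pr(h)|+C_0\lambda^{14/5}.
\]
For large $\tau_0$, the function $4C_0\lambda^{24/5}$ is a supersolution of this inequality, and $\pr(h)=0$ initially. Hence $|\pr(h)|\leq4C_0\lambda^{24/5}$, which proves the bound on $\Phi$.

Estimate \eqref{small} follows from Lemma~\ref{Error}, because $s\geq\lambda/2$ and $\beta<\frac52$.
\end{proof}

\begin{lemma}\label{Tip}
Given $P\geq10$ and $\ve>0$, if $\tau_0$ is large enough, then
\[
  |h|+s|\nabla h|\leq\ve w\qquad\text{wherever }s\leq2P\lambda.
\]
\end{lemma}

\begin{proof}
Suppose that this fails at times $\tau_i$ for a sequence of solutions whose initial times tend to infinity. Rescale parabolically by $\ell_i:=\ell(\tau_i)$, translate $\tau_i$ to time zero, and divide $h$ by $\lambda(\tau_i)^\beta/\ell_i$.

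By \eqref{slow}, the background metrics converge to the static metric $g_X$. By Lemma~\ref{Derivatives} and \eqref{small}, a subsequence of the rescaled tensors converges, with all spatial derivatives, to a solution of $\pl_th_\infty=\Delta_Lh_\infty$ with $|h_\infty|\leq3/s$. If the rescaled initial times stay bounded, then $h_\infty$ vanishes initially, since $b$ is supported in $\{s\geq r_1\}$. In that case we extend it by zero to earlier times. So $h_\infty$ is always defined on $X\times(-\infty,0]$, and by assumption it is nonzero at time zero.

The rescaling divides $\pr(h)$ by $\ell_i\lambda(\tau_i)^\beta$. Lemma~\ref{Damping} gives $|\pr(h)|\leq C\lambda^{24/5}$, and $\frac{24}5>\beta+1$. Since $s^{-5}$ is integrable on $X$, dominated convergence shows that $h_\infty$ is orthogonal to the $\phi_a$ at all times. This contradicts Lemma~\ref{Liouville}.
\end{proof}

\subsection{Estimates in the parabolic region}
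Given $P\geq10$, define
\[
  \check h:=\big(1-\chi(s/P\lambda)\big)h.
\]
Using the coordinate $y$, we regard $\check h$ as a tensor on $N$ that vanishes near $x_0$. For large $\tau_0$, its initial value is $b$. Let
\[
  f:=(\pl_\tau-L)\check h,
\]
where the time derivative is now taken at fixed points of $N$.

\begin{lemma}\label{Source}
There is a constant $C_1$ such that for every $P\geq10$, if $\tau_0$ is large enough depending on $P$, then $|f|\leq C_1P^{-4}ws^{-2}$.
\end{lemma}

\begin{proof}
Where $s\geq P\lambda$, we have $G-g_N=\cO(\lambda^4s^{-4})=\cO(P^{-4})$. By Lemma~\ref{Derivatives}, replacing the Lichnerowicz Laplacian of $G$ by that of $g_N$ costs at most $CP^{-4}ws^{-2}$.

The two time derivatives differ by the Lie derivative along $\chi(s/r_0)\dot\zeta^aA_a$. Applied to $h$, this is $\cO(\lambda^4s^{-4}w)=\cO(\lambda^2ws^{-2})$. The other terms in \eqref{h-eq} are controlled by \eqref{small}. The terms that contain a derivative of the cutoff are supported in $\{s\leq2P\lambda\}$ and are bounded by $Cs^{-2}(|h|+s|\nabla h|)$. By Lemma~\ref{Tip}, these last three contributions together are at most $P^{-4}ws^{-2}$ once $\tau_0$ is large.
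\end{proof}

We next solve the linear equation on $N$ with the required decay.

\begin{lemma}\label{Linear}
Let $f$ be a measurable tensor on $N\times[\tau_0,\infty)$ with $|f|\leq\ve ws^{-2}$. Define $\Lambda f\in\cV$ by
\[
  \Pi\Lambda f=-\int_{\tau_0}^\infty e^{(\tau_0-\sigma)L}\Pi f(\sigma)\,\rd\sigma.
\]
Then there is a constant $C_2$, independent of $\tau_0$, $\ve$, and $f$, such that
\[
  u(\tau):=e^{(\tau-\tau_0)L}\Lambda f+\int_{\tau_0}^\tau e^{(\tau-\sigma)L}f(\sigma)\,\rd\sigma
  \qquad\text{satisfies}\qquad |u|\leq C_2\ve w.
\]
\end{lemma}

\begin{proof}
Since $s^{-3}$ is integrable, $\|f(\sigma)\|_{L^1}\leq C\ve e^{-\gamma\sigma}$. Let $\epsilon_0>0$ be the distance from $-\gamma$ to the spectrum of $L$. On $\cE$, one has $\|e^{-tL}\|\leq e^{(\gamma-\epsilon_0)t}$ for $t\geq0$. So $\Lambda f$ is well defined, and
\[
  \Pi u(\tau)=-\int_\tau^\infty e^{(\tau-\sigma)L}\Pi f(\sigma)\,\rd\sigma
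\]
is bounded pointwise by $C\ve e^{-\gamma\tau}$. In particular, $|\Lambda f|\leq C\ve e^{-\gamma\tau_0}$.

For $t\geq1$, the operator $e^{tL}(1-\Pi)$ maps $L^1$ to $L^\infty$ with norm at most $Ce^{-(\gamma+\epsilon_0)t}$. For $t\leq1$, it is uniformly bounded on $L^\infty$. So the initial term and the times $\sigma\leq\tau-1$ contribute at most $C\ve e^{-\gamma\tau}$ to $(1-\Pi)u$.

For the remaining times, $\Pi f$ is bounded, and $|e^{tL}f|\leq Ce^{t\Delta}|f|$ for $t\leq1$. The Gaussian bound for the scalar heat kernel gives
\[
  \int_0^1\big(e^{t\Delta}s^{-3}\big)(x)\,\rd t\leq C\int_N\frac{\rd y}{d(x,y)^{2}\,s(y)^{3}}\leq\frac C{s(x)}.
\]
Since $s$ is bounded above, the lemma follows.
\end{proof}

\section{Constructing suitable initial data}\label{InitialData}

We now prove Proposition~\ref{PropB}. Fix $P\geq10$ with $C_1C_2P^{-4}\leq\frac14$. Then take $\tau_0$ large enough for the lemmas of Section~\ref{Tube}, with $\ve=\frac12$ in Lemma~\ref{Tip}. We will increase it once more below.

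For $(b,c)\in\cB$, solve \eqref{system} for as long as the solution lies in the tube, and put $\vartheta(\tau):=\chi(\sn(\tau))$. Since $\sn$ is nondecreasing, $\vartheta$ vanishes once $\sn\geq2$. We extend $\vartheta f$ and $\vartheta\Phi$ by zero to all of $[\tau_0,\infty)$.

Let $u$ be the solution that Lemma~\ref{Linear} assigns to the source $\vartheta f$, and let
\[
  \hat\eta(\tau):=-\int_\tau^\infty e^{(\tau-\sigma)\sB}\,\vartheta(\sigma)\Phi(\sigma)\,\rd\sigma.
\]
Because $-\nu$ is the lowest eigenvalue of $\sB$, we have $\|e^{-t\sB}\|=e^{\nu t}$ for $t\geq0$. By Lemma~\ref{Damping}, $|\vartheta\Phi|\leq Ce^{-7\nu\sigma/5}$. Together with Lemmas~\ref{Source} and \ref{Linear}, this gives, for large $\tau_0$,
\begin{equation}\label{improved}
  |u|_{g_N}\leq\tfrac14w,\qquad |\hat\eta|\leq C\lambda^{14/5}\leq\tfrac12\lambda^\beta.
\end{equation}
So the formula
\[
  \Psi(b,c):=\big(u(\tau_0),\hat\eta(\tau_0)\big)
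\]
defines a map $\Psi:\cB\to\cB$.

This map is continuous. To see this, fix a time $\sigma$ and data $(b,c)$. If the solution is still in the tube at time $\sigma$, then $\vartheta f$ and $\vartheta\Phi$ at that time depend continuously on the data. If it is not, then $\sn>2$ at some earlier time. This persists for nearby data, so that $\vartheta(\sigma)=0$ for all of them. The bounds of Lemmas~\ref{Damping} and \ref{Source} are uniform in the data, so dominated convergence applies to both integrals defining $\Psi$.

By Brouwer's theorem, $\Psi$ has a fixed point. Consider the corresponding solution on an interval $[\tau_0,\tau_1]$ on which $\sn\leq1$. There $\vartheta=1$. So $\check h$ and $u$ solve the same linear equation with the same initial value. The same is true of $\eta$ and $\hat\eta$, since $\dot\eta=\sB\eta+\Phi$. Hence $\check h=u$ and $\eta=\hat\eta$ on this interval.

By \eqref{improved}, it follows that $|\eta|\leq\frac12\lambda^\beta$, and that $|h|\leq\frac12w$ wherever $s\geq2P\lambda$. Lemma~\ref{Tip} gives $|h|\leq\frac12w$ elsewhere. Thus $\sn(\tau_1)\leq\frac12$. Since $\sn$ is continuous and starts below $1$, it never reaches $1$. By Lemma~\ref{Derivatives}, the solution exists for all $\tau\geq\tau_0$, and
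\begin{equation}\label{final}
  g=G_{\zeta(\tau)}+\cO(\lambda^\beta s^{-1}),\qquad |\zeta(\tau)-\lambda^2\mathbf e|\leq\lambda^\beta.
\end{equation}

It remains to read off the asymptotics. By \eqref{final}, $g(\tau)$ converges to $g_N$ smoothly away from $x_0$. The regions $\{s\leq r\}$ have diameter at most $Cr$, so the convergence also holds in the Gromov--Hausdorff sense. Moreover, $\lambda^{-2}g(\tau)$, based at the tip, converges smoothly to $g_X$.

For $s\leq r_0$, one has $\Rm(G)=\Rm(g_\zeta)+\cO(1)$, and for $s\geq r_0$ the curvature of $G$ is bounded. So
\[
  \lambda^2|\Rm(g)|\leq C(\lambda/s)^6+C\lambda^{\beta-1}.
\]
The curvature is therefore largest where $s/\lambda$ is bounded, and
\[
  \lambda^2\max|\Rm(g(\tau))|\longrightarrow c_0:=\max|\Rm(g_X)|>0.
\]
Because the two-sphere in $X$ is homogeneous and is the set where $|\Rm(g_X)|$ is largest, the limit $g_X$ is also obtained with base points of maximal curvature.

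Finally, pull $g(\tau)$ back by the flow of $-Z$, which turns \eqref{DeTurck} into \eqref{rescaled}. Put $T:=e^{-\tau_0}$ and $t:=T-e^{-\tau}$, and multiply the metric by $T-t$. The result is a smooth Ricci flow on $M(N)\times[0,T)$. Since $\lambda^2=(T-t)^\nu$, it satisfies
\[
  \max|\Rm(\cdot,t)|\sim\frac{c_0}{(T-t)^{1+\nu}}=\frac{c_0}{(T-t)^{p}}.
\]
This proves Proposition~\ref{PropB}, and with it the main theorem.\qed

\end{document}
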